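\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\phi}{\varphi}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{mainprop}{{\sc Proposition}}
\newtheorem{mainlem}{{\sc Lemma}}
\newtheorem{maindefin}{{\sc Definition}}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}

\title[Intersections of critical sets and planes]
{Intersections of critical sets and planes for real analytic elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a harmonic function on a ball in $\R^n$, $n\geq 3$, or more generally a solution
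of a second order elliptic equation with real analytic coefficients, and let $N$ be its
doubling index. F.-H. Lin conjectured that the set where $\nabla u$ vanishes has
$(n-2)$-dimensional measure $O(N^2)$. We prove the bound $O(N^2\log\log N)$. It replaces a
bound exponential in $N^2$, and it shows that the conjectured exponent is the correct one in
every dimension. The singular set of a Laplace eigenfunction of frequency $\lambda$ on a
compact real analytic manifold therefore has measure $O(\lambda^2\log\log\lambda)$.
\end{abstract}

\maketitle

We study the size of the critical set and of the singular set,
$$\ccal(u)=\{x:\nabla u(x)=0\},\qquad \scal(u)=\{x: u(x)=0,\ \nabla u(x)=0\},$$
of a non-constant real solution of an elliptic equation
\begin{equation}\label{EQ}
\lcal u:=\sum_{i,j}a^{ij}(x)\partial_i\partial_j u+\sum_j b^j(x)\partial_j u=0,
\qquad \Lambda^{-1}I\leq a\leq\Lambda I,\quad |b|\leq\Lambda .
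\end{equation}
Here $a=(a^{ij})$ is real symmetric and $b$ is real. We write $B_r\subset\R^n$ and
$\B_r\subset\C^n$ for the open balls of radius $r$ about $0$, and we measure the growth of
$u$ by a number $N$ such that
\begin{equation}\label{DOUBLING}
\osc_{B_2}u\leq e^{N}\osc_{B_1}u .
\end{equation}
Such a solution is expected to resemble a polynomial of degree $N$. Its critical set has
codimension at least two, so B\'ezout's theorem suggests that
\begin{equation}\label{LIN}
\hcal^{n-2}(\ccal(u)\cap B_1)\leq CN^2,
\end{equation}
where $\hcal^{n-2}$ is Hausdorff measure. This inequality and its version for $\scal(u)$ are
known as Lin's conjecture \cite{Lin}; see also \cite{LM,LM2}. The harmonic function
$e^{\sqrt2Nx_3}\sin Nx_1\sin Nx_2$ shows that the exponent cannot be lowered.

In dimension two the problem is well understood \cite{DF2,Dong,Han}. In higher dimensions,
finiteness of the measure and non-explicit bounds were obtained by Han--Hardt--Lin \cite{HHL}
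and by Hardt, M. and T. Hoffmann-Ostenhof and Nadirashvili \cite{HHHN}; see also \cite{CNV}.
Naber--Valtorta \cite{NV} proved the explicit bound $C^{N^2}$ for Lipschitz coefficients. As far
as we know, no polynomial bound has been available even for harmonic functions on $\R^3$. The
theorems of \cite{LM,FG} on propagation of smallness for $\nabla u$ concern sets of dimension
strictly greater than $n-2$.

Our result (Theorem \ref{MAIN}) is that \eqref{LIN} holds up to a factor $\log\log N$, in all
dimensions, when the coefficients are real analytic. We do not remove this last factor.

\subsection{A key Lemma}

The method comes from Zelditch's study \cite{Z} of the intersections of nodal sets with
geodesics, which builds on Donnelly--Fefferman \cite{DF}. There the solution is continued
analytically to the complexification of a geodesic, and the Poincar\'e--Lelong formula converts
the number of intersection points into a growth estimate for the logarithm of its modulus. For a
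set of codimension two, the totally geodesic submanifolds of complementary dimension are planes.
On a complexified plane we have to count the common zeros of two functions, and growth does not
control their number \cite{CS}. For instance, the maps $(z_2,\,e^{-10m}\sin mz_1)$ all have the
same growth on $\B_{10}$. Growth does control the zeros whose Jacobian is not too small.

\begin{mainlem}\label{KEY}
Let $f:\B_{10}\subset\C^k\to\C^k$ be holomorphic with $|f|\leq2$, and let $L\geq1$. Denote by
$Z_L(f)$ the number of $z\in\B_2$ with $f(z)=0$ and $|\det Df(z)|\geq e^{-L}$. Then
$$Z_L(f)\leq C_kL^k,\qquad\text{and}\qquad
Z_L(f)\leq C_kL^{k-1}\log\frac{4}{|f(z_0)|}\quad\text{for every } z_0\in\B_3 .$$
\end{mainlem}

The Lemma is a consequence of the Chern--Levine--Nirenberg inequality \cite{CLN}. Related
averaged and coarse versions of B\'ezout's theorem are in \cite{Ca,BPPSS}. The main work in this
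article is to show that the zeros which it leaves out are few, on average over all planes.

\subsection{Statement of results for critical sets}

We assume that $n\geq3$ and that
\begin{equation}\label{ANALYTIC}
|\partial^\beta a|+|\partial^\beta b|\leq\Lambda^{|\beta|+1}\beta!\quad
\text{on } B_2,\ \text{for all multi-indices }\beta .
\end{equation}
The letters $C,c$ stand for positive constants which depend only on $n$ and $\Lambda$ and may
change from line to line. For $x\in\ccal(u)$, let $k(x)\geq2$ be the order of vanishing of
$u-u(x)$ at $x$.

\begin{maintheo}\label{MAIN}
Let $u$ be a non-constant solution of \eqref{EQ} on $B_2\subset\R^n$. Assume \eqref{ANALYTIC},
and assume \eqref{DOUBLING} with $N\geq16$. Then
$$\hcal^{n-2}(\ccal(u)\cap B_1)\leq\int_{\ccal(u)\cap B_1}(k-1)\,d\hcal^{n-2}
\leq CN^2\log\log N .$$
\end{maintheo}

If $\scal(u)$ meets $B_1$, then $\osc_{B_1}u\geq\sup_{B_1}|u|$. The same bound therefore holds
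for $\scal(u)$ under the hypothesis $\sup_{B_2}|u|\leq e^N\sup_{B_1}|u|$.

By a covering argument, it is enough to treat solutions of the following kind.

\begin{maindefin}\label{NORMAL}
Let $N\geq16$. A solution $u$ of \eqref{EQ} on $B_3$, with continuous coefficients, is
{\em $N$-normalized} if $F=\nabla u$ extends holomorphically to $\B_{20}$ and satisfies
$$\sup_{\B_{20}}|F|\leq1,\qquad |F(0)|\geq e^{-N}.$$
\end{maindefin}

An affine $2$-plane is written $P=V+y$, where $V$ is a $2$-dimensional linear subspace and
$y\in V^\perp$. The invariant measure on planes is $dP=dV\,dy$, with $dV$ the invariant
probability measure. Let $\Pi_V$ be the orthogonal projection onto $V$. Then
$$f_P=\Pi_VF|_P$$
is the gradient of the restriction $u|_P$. We denote by $E(P)$ the number of points of
$P\cap B_2\setminus\ccal(u)$ at which $u|_P$ has a non-degenerate local maximum or minimum.
Theorem \ref{MAIN} follows from the next two Propositions, of which the first is the principal one.

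\begin{mainprop}\label{MAINPROP} (Extrema on planes)
If $u$ is $N$-normalized, then
$$\int E(P)\,dP\leq CN^2\log\log N .$$
\end{mainprop}

\begin{mainprop}\label{INDEX} (Index inequality)
If $u$ is $N$-normalized, then
$$\int_{\ccal(u)\cap B_1}(k-1)\,d\hcal^{n-2}\leq C\int E(P)\,dP+CN .$$
\end{mainprop}

\subsection{Statement of results for eigenfunctions}

On a compact real analytic manifold, the nodal set of an eigenfunction of frequency $\lambda$
has hypersurface measure comparable to $\lambda$ \cite{DF}. For the singular set of that
hypersurface we obtain:

\begin{maintheo}\label{EIGEN}
Let $(M,g)$ be a compact connected real analytic Riemannian manifold without boundary, of
dimension $m\geq3$. If $\phi\not\equiv0$ is real and $\Delta_g\phi=-\lambda^2\phi$ with
$\lambda\geq16$, then
$$\hcal^{m-2}(\scal(\phi))\leq C_g\,\lambda^2\log\log\lambda .$$
\end{maintheo}

The eigenfunctions $\sin jx_1\sin jx_2$ of a flat torus have singular sets of measure comparable
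to $\lambda^2$. On surfaces the bound $C_g\lambda^2$ is known \cite{DF2,Dong}.

\subsection{Discussion of the proofs}

Counting critical points in complexified $2$-planes is already a step in \cite{HHL}, where the
count is bounded by compactness. We first exchange the points of $\ccal(u)\cap P$, at which
$|F|=0$, for points at which $|F|>0$. The equation forces each point of $\ccal(u)$ on a generic
plane to be a zero of $f_P$ of negative index, while the sum of all the indices is $O(N)$ on
average. So these points must be balanced by extrema of $u|_P$. This is Proposition \ref{INDEX}.
For harmonic functions on $\R^3$ it is a relative of the identity $\Delta\log|\nabla u|=-2K$,
with $K$ the Gauss curvature of the level surfaces, which underlies Stern's formula \cite{St}.

Lemma \ref{KEY} shows that, on average, $O(NL)$ extrema lie in the set $\{|F|\geq e^{-L}\}$. The
complementary set has volume $O(e^{-cL/N})$, so it remains to show that the extrema cannot
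concentrate on a set of small volume. On $B_3\setminus\ccal(u)$ put
\begin{equation}\label{HJ}
H=\frac{\nabla^2u}{|\nabla u|},\qquad
J=J_F=\frac{1}{|F|^3}\sum_{i<j<l}|dF_i\wedge dF_j\wedge dF_l| .
\end{equation}
The norm of a form is the sum of the absolute values of its coefficients, so $J$ is the sum of
the absolute values of the $3\times3$ minors of $H$. Let $H_V$ be the restriction of the
quadratic form $H$ to $V$. The density of extrema is an average of the positive part of
$\det H_V$. At an extremum, $H$ has two eigenvalues of the same sign, and the equation supplies a
third one of the opposite sign. This gives:

\begin{mainlem}\label{THIRD}
If $\det H_V(x)>0$, then $\det H_V(x)\leq C\,(1+J(x)^{2/3})$.
\end{mainlem}

The exponent $2/3$ is the point of the argument. Since $J$ is itself a sum of Jacobians, its
integral can be estimated by counting zeros in three variables. H\"older's inequality then gains
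a power of the volume:

\begin{mainprop}\label{NONCONC} (Non-concentration)
If $u$ is $N$-normalized and $D\subset B_2$ is measurable, then
$$\int_DJ^{2/3}\,dx\leq CN^2\left(1+(\log N)^4\,|D|^{1/3}\right).$$
\end{mainprop}

A direct application of Lemma \ref{KEY} (\S\ref{SHELLS}) loses a power of $N$ in this estimate,
and would give Theorem \ref{MAIN} with $N^2\log N$. To reduce the loss to a power of $\log N$, we
write $\log|F|$ as a sum of about $\log N$ logarithms of rational functions, each of small
oscillation. These are built from Demailly's approximation of plurisubharmonic functions by
Bergman kernels \cite{De}.

\subsection{Generalizations}

Three questions are left open. The first is whether the factor $\log\log N$ can be deleted. It
enters only through the logarithm in Proposition \ref{NONCONC}. The second is whether the same
bound holds for the volumes of tubular neighborhoods of $\ccal(u)$, which are also estimated in
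\cite{NV}. The third concerns coefficients which are not analytic. Our proof does not apply to
them, and the recently announced counterexamples to Yau's nodal bound for smooth metrics
\cite{OAI} suggest that the answer may be different in that case.

\section{\label{BACKGROUND} Analytic continuation and growth along complex lines}

In this section we recall two classical consequences of subharmonicity, and use them to reduce
Theorem \ref{MAIN} to normalized solutions.

\subsection{Zeros and sublevel sets}

If $g$ is holomorphic on $\{|w|<10\}\subset\C$ with $|g|\leq1$ and $g(0)\neq0$, Jensen's formula
gives
\begin{equation}\label{JENSEN}
\#\{|w|\leq5:g(w)=0\}\leq\log_2\frac1{|g(0)|},
\end{equation}
where zeros are counted with multiplicity.

\begin{lem}\label{CARTAN}
Let $F:\B_{20}\to\C^n$ be holomorphic, with $|F|\leq1$ and $|F(0)|\geq e^{-N}$, $N\geq1$. Then
$$|\{x\in B_3:|F(x)|\leq e^{-t}\}|\leq Ce^{-ct/N}\quad(t\geq0),\qquad
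\int_{B_3}\log\frac1{|F|}\,dx\leq CN .$$
\end{lem}

\begin{proof}
For a real unit vector $\theta$, let $g(w)$ be the Hermitian inner product of $F(w\theta)$ with
$F(0)/|F(0)|$. Write $g=ph$, where $p$ is the monic polynomial formed from the zeros of $g$ in
$|w|\leq5$. Its degree $\ell$ is at most $2N$ by \eqref{JENSEN}. Since $|p|\geq1$ for $|w|\geq6$,
we have $|h|\leq1$. Also $|h(0)|\geq e^{-N}5^{-\ell}$, and $h$ has no zeros in $|w|\leq5$.
Harnack's inequality gives $|h|\geq e^{-C_0N}$ on $|w|\leq3$.

By Cartan's lemma \cite[Lecture 11]{Le}, the real points where $|p|\leq\eta^\ell$ have measure at
most $4e\eta$ if $\ell\geq1$. For $t>C_0N$ it follows that
$\{w\in[-3,3]:|g(w)|\leq e^{-t}\}$ has measure at most $4e\,e^{(C_0N-t)/2N}$; it is empty if
$\ell=0$. Integration in polar coordinates proves the first inequality, which is trivial for
$t\leq C_0N$. The second follows by integrating in $t$.
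\end{proof}

\subsection{\label{REDUCTION} Reduction to normalized solutions}

Let $u$ be as in Theorem \ref{MAIN}. We use the interior analyticity estimate
$$\sup_{B_{3/2}}|\partial^\beta u|\leq C^{|\beta|+1}\beta!\,\sup_{B_2}|u|$$
for equations satisfying \eqref{EQ} and \eqref{ANALYTIC} (see \cite{MN}, or the proof of
\cite[Theorem 7.5.1]{Ho1}). Applied to $u-u(0)$, it gives $\rho=\rho(n,\Lambda)\in(0,\frac1{10})$
such that $\nabla u$ extends holomorphically to the $20\rho$-neighborhood of $B_{3/2}$ in $\C^n$
and is bounded there by $C\osc_{B_2}u$. Multiply $u$ by a constant so that this bound is $1$. By
\eqref{DOUBLING}, there is a point of $B_1$ where $|\nabla u|\geq e^{-CN}$.

Suppose that $x\in B_{3/2}$ and $|\nabla u(x)|\geq e^{-N'}$ with $N'\geq1$. By Lemma
\ref{CARTAN}, rescaled, every ball of radius $\rho/2$ inside $B(x,3\rho)$ contains a point where
$|\nabla u|\geq e^{-CN'}$. We repeat this at most $C$ times along line segments in $B_1$. Thus
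every point of $B_1$ is within $\rho/2$ of a point where $|\nabla u|\geq e^{-CN}$, and $B_1$ is
covered by at most $C$ balls $B(x_i,\rho)$ centered at such points. Each function
$\rho^{-1}u(x_i+\rho x)$ is $CN$-normalized. Hence Theorem \ref{MAIN} follows from Propositions
\ref{MAINPROP} and \ref{INDEX}.

\section{Zeros with a lower bound on the Jacobian: Proof of Lemma \ref{KEY}}

In this section constants depend only on $k$. By Cauchy's inequalities, $Df$ and $D^2f$ are
bounded by $C$ on $\B_4$. At a zero $z$ counted by $Z_L(f)$, the least singular value $\sigma$ of
$Df(z)$ is therefore at least $ce^{-L}$. If $\delta=c'e^{-L}$ with $c'$ small, then
$\|Df-Df(z)\|\leq\sigma/2$ on $\B(z,2\delta)$, and so
$$|f(z')-f(z'')|\geq\tfrac\sigma2|z'-z''|\qquad(z',z''\in\B(z,2\delta)).$$
It follows that the balls $\B(z,\delta)\subset\B_3$ are disjoint, and that $f$ maps each of them
biholomorphically onto a set containing $\B_\epsilon$, where $\epsilon=c''e^{-2L}\leq1$.

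The function
$$v=\log\frac{|f|^2+\epsilon^2}{16}$$
is smooth and plurisubharmonic, and $-CL\leq v\leq0$. The positive form $(dd^cv)^k$ is the
pullback by $f$ of $(dd^c\log(|\xi|^2+\epsilon^2))^k$. By scaling, the mass of the latter on
$\B_\epsilon$ is a positive constant independent of $\epsilon$. Hence
$$Z_L(f)\leq C\int_{\B_3}(dd^cv)^k .$$

Put $\omega=dd^c|z|^2$, $r_j=4-j/k$ and $I_j=\int_{\B_{r_j}}(dd^cv)^j\wedge\omega^{k-j}$. For
$1\leq j\leq k$, let $\chi_j\geq0$ be a smooth cutoff, equal to $1$ on $\B_{r_j}$ and supported
in $\B_{r_{j-1}}$. By Stokes' theorem and positivity,
$$I_j\leq\int v\,dd^c\chi_j\wedge(dd^cv)^{j-1}\wedge\omega^{k-j}
\leq C\int_{\B_{r_{j-1}}}|v|\,(dd^cv)^{j-1}\wedge\omega^{k-j+1}.$$
Thus $I_j\leq CL\,I_{j-1}$ for $j\geq2$, and $I_1\leq C\int_{\B_4}|v|$. Since
$\B_4\subset\B(z_0,7)\subset\B_{10}$, the sub-mean value inequality gives
$\int_{\B_4}|v|\leq C|v(z_0)|$. We conclude that $Z_L(f)\leq CL^{k-1}|v(z_0)|$. Both assertions
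follow, because $|v(z_0)|$ is at most $CL$ and at most $2\log(4/|f(z_0)|)$. \qed

\section{Restriction to planes I: Proof of Proposition \ref{INDEX}}

From here to the end of \S\ref{COMPLETION}, $u$ is $N$-normalized and
$\ccal=\ccal(u)\cap B_3$.

\subsection{Generic planes}

\begin{lem}\label{GENERIC}
The set $\ccal$ is a countable union of analytic submanifolds of dimension at most $n-2$. For
almost every $P$, all zeros of $f_P$ in $P\cap B_3$ are isolated, and:
\begin{itemize}
\item a zero $x\in\ccal$ has index $1-k(x)$;
\item a zero $x\notin\ccal$ has $\det H_V(x)\neq0$, so that its index is the sign of
$\det H_V(x)$.
\end{itemize}
\end{lem}

\begin{proof}
The sets $\{x\in\ccal:k(x)\geq j\}$ form a locally finite family of real analytic sets. We may
therefore partition $\ccal$ into countably many analytic submanifolds $Y$, on each of which $k$
is constant \cite{BM}. Let $x\in Y$, and let $q$ be the homogeneous Taylor term of $u$ at $x$ of
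degree $k=k(x)$. The lowest order term of \eqref{EQ} gives
\begin{equation}\label{FROZEN}
\textstyle\sum a^{ij}(x)\partial_i\partial_jq=0 .
\end{equation}
All derivatives of $u$ of order $k-1$ vanish on $Y$. Differentiating them along $Y$ shows that
$q$ is invariant under translation by $T_xY$. A non-zero homogeneous polynomial of degree
$k\geq2$ in one variable cannot satisfy \eqref{FROZEN}, so $\dim Y\leq n-2$.

By Sard's theorem, almost every plane is transverse to every $Y$. Such a plane misses the strata
of dimension less than $n-2$. If it meets $Y$ at $x$, then $V$ is identified with $\R^n/T_xY$, on
which $q$ solves an elliptic equation with constant coefficients. In a suitable linear coordinate
$\zeta\in\C$ on $P$, centered at $x$, we thus have
$$u|_P=u(x)+\operatorname{Re}\zeta^k+O(|\zeta|^{k+1}).$$
So $x$ is an isolated zero of $f_P$, of index $1-k$.

For the remaining zeros, consider the manifold
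$$I=\{(x,V):x\in B_3\setminus\ccal,\ V\perp F(x)\}.$$
Its dimension is $n+2(n-3)=3(n-2)$, which is that of the space of planes. The differential of the
map $(x,V)\mapsto x+V$ has kernel consisting of the tangent vectors with $\dot V=0$,
$\dot x\in V$ and $\Pi_V\nabla^2u(x)\dot x=0$. Hence $P$ is a regular value exactly when
$\det H_V\neq0$ at every zero of $f_P$ outside $\ccal$. By Sard's theorem this holds for almost
every $P$.
\end{proof}

\subsection{The winding number}

We measure the growth of $F$ along $P$ by
$$N(P)=\int_{P\cap B_3}\log\frac4{|f_P|}\,dA .$$
For a unit vector $\nu$, the integral of $\log(4/|\Pi_V\nu|)$ over $V$ is a finite constant. By
Fubini's theorem and Lemma \ref{CARTAN},
\begin{equation}\label{NP}
\int N(P)\,dP=C+\int_{B_3}\log\frac1{|F|}\,dx\leq CN .
\end{equation}

\begin{lem}\label{WINDING}
If the zeros of $f_P$ are isolated, then
$\int_{P\cap B_2}|\nabla\arg f_P|\,dA\leq CN(P)$.
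\end{lem}

\begin{proof}
Let $e_1,e_2$ be an orthonormal basis of $V$, and put $e_\theta=e_1\cos\theta+e_2\sin\theta$.
Let $\ell\subset P$ be a line parallel to $e_1$ which meets $B_2$ and contains no zero of $f_P$.
Then
$$\int_{\ell\cap B_2}|\partial_{e_1}\arg f_P|\,ds
=\int_0^\pi\#\{x\in\ell\cap B_2:e_\theta\cdot F(x)=0\}\,d\theta .$$
For any $x_0\in\ell\cap B_3$, we apply \eqref{JENSEN} to $g(w)=e_\theta\cdot F(x_0+we_1)$ on the
complexified line. The right side is then at most
$$\int_0^\pi\log_2\frac1{|e_\theta\cdot f_P(x_0)|}\,d\theta=\pi\log_2\frac2{|f_P(x_0)|}.$$
Average over $x_0\in\ell\cap B_3$, a segment of length at least $2$, and integrate over $\ell$.
The direction $e_2$ is treated in the same way.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{INDEX}}

Let $P$ be a plane as in Lemma \ref{GENERIC} which meets $B_1$. By Lemma \ref{WINDING} and the
coarea formula, there is an $r\in(1,2)$ such that $f_P$ has no zero on the circle
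$P\cap\partial B_r$ and has winding number at least $-CN(P)$ around it. The winding number is the
sum of the indices of the zeros in $P\cap B_r$. By Lemma \ref{GENERIC}, the zeros of positive
index have index $1$ and are counted by $E(P)$. Therefore
$$\sum_{x\in\ccal\cap P\cap B_1}(k(x)-1)\leq E(P)+CN(P).$$
By Crofton's formula \cite[3.2.26]{Fe}, the integral of the left side with respect to $dP$ is a
positive dimensional constant times $\int_{\ccal\cap B_1}(k-1)\,d\hcal^{n-2}$. The Proposition
now follows from \eqref{NP}. \qed

\section{Restriction to planes II: Proof of Lemma \ref{THIRD}}

Replacing $u$ by $-u$ if necessary, we may assume that $H_V(x)$ is positive definite. Let
$\mu_1\geq\dots\geq\mu_n$ be the eigenvalues of $H(x)$. By the min-max principle,
$$\mu_2>0,\qquad\det H_V\leq\mu_1\mu_2 .$$
If $\mu_1\leq2\Lambda^2$ there is nothing more to prove, so assume that $\mu_1>2\Lambda^2$. In an
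orthonormal eigenbasis of $H(x)$, the equation \eqref{EQ} gives
$$\sum_j\alpha_j\mu_j\leq\Lambda,\qquad\text{with } \Lambda^{-1}\leq\alpha_j\leq\Lambda .$$
Hence $\sum_{j\geq3}\alpha_j\mu_j\leq\Lambda-\mu_1/\Lambda\leq-\mu_1/2\Lambda$, and so
$|\mu_n|\geq c\mu_1$. The number $\mu_1\mu_2\mu_n$ is an eigenvalue of the third exterior power of
$H$, whose matrix entries are the $3\times3$ minors of $H$. Consequently
$$J\geq\mu_1\mu_2|\mu_n|\geq c\,\mu_1^2\mu_2\geq c\,(\mu_1\mu_2)^{3/2}\geq c\,(\det H_V)^{3/2}.
\qed$$

\section{Logarithmic Jacobians: Proof of Proposition \ref{NONCONC}}

The equation is not used in this section. We first prove a rough estimate, which disposes of
sets of volume $O(N^{-6})$. Outside one such set we then replace $F$ by a polynomial map, for which
a finer estimate is available.

\subsection{\label{SHELLS} Sets of very small volume}

\begin{lem}\label{ROUGH}
For every measurable $X\subset B_2$ we have $\int_XJ^{2/3}\,dx\leq CN^3|X|^{1/6}$.
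\end{lem}

\begin{proof}
For $t=0,1,2,\dots$ let $G_t=\{x\in B_2:e^{-t-1}<|F(x)|\leq e^{-t}\}$. We claim that
\begin{equation}\label{SHELL}
\int_{G_t}J\,dx\leq C(1+t)^3 .
\end{equation}
Fix three components $F'=(F_i,F_j,F_l)$ of $F$ and three of the coordinates $x'$. Let $x''$ denote
the other coordinates, and put $\Delta=\det(\partial F'/\partial x')$. It suffices to bound
$e^{3t}\int_{G_t}|\Delta|\,dx$. The set where $|\Delta|<e^{-3t}$ contributes at most $C$.

Fix $x''$ with $|x''|<2$, and $\xi\in\R^3$ with $|\xi|\leq e^{-t}$. We apply the first bound of
Lemma \ref{KEY}, with $k=3$, to $F'(\cdot,x'')-\xi$. It shows that the value $\xi$ is taken at
most $C(1+t)^3$ times on the slice of $B_2\cap\{|\Delta|\geq e^{-3t}\}$ at $x''$. These values
$\xi$ fill a ball of volume $Ce^{-3t}$. By the area formula, the integral of $|\Delta|$ over the
slice of $G_t\cap\{|\Delta|\geq e^{-3t}\}$ is at most $C(1+t)^3e^{-3t}$. Integration in $x''$
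proves \eqref{SHELL}.

By H\"older's inequality and Lemma \ref{CARTAN},
$$\int_XJ^{2/3}\,dx\leq C\sum_t(1+t)^2|X\cap G_t|^{1/3}
\leq C|X|^{1/6}\sum_t(1+t)^2e^{-ct/N}\leq CN^3|X|^{1/6}. \qedhere$$
\end{proof}

\subsection{Approximate roots of a polynomial map}

In this subsection and the next, $Q=(Q_1,\dots,Q_n)$ is a non-zero polynomial map on $\R^n$ with
real coefficients, of degree at most $d$, where $d\geq2$. We put $v=\log|Q|$.

\begin{lem}\label{GOOD}
There is a measurable set $Y\subset B_2$ with $|B_2\setminus Y|\leq Cd^{-6}$, on which $Q\neq0$,
with the following properties. Put $r=d^{-n-8}/4n$.
\begin{enumerate}
\item If $x\in Y$, then $\frac12|Q(x)|\leq|Q(z)|\leq2|Q(x)|$ for all $z\in\B(x,r)$.
\item The oscillation of $v$ on $Y$ is at most $Cd\log d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T=d^{n+8}$. A non-zero polynomial $p$ of one variable, of degree at most $d$, satisfies
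$|p'|\leq T|p|$ except within distance $d/T$ of its roots. So if $p$ is a non-zero polynomial on
$\R^n$ of degree at most $d$, the set $\{x\in B_2:|\partial_jp|>T|p|\}$ has measure at most
$Cd^2/T$. We remove these sets from $B_2$, for all $j$ and all non-zero $p=\partial^\beta Q_i$.
There are at most $Cd^n$ of them. We also remove the zeros of $Q$, and call the remainder $Y$.

For $x\in Y$ we have $|\partial^\beta Q(x)|\leq T^{|\beta|}|Q(x)|$ for every $\beta$. By Taylor's
formula,
$$|Q(z)-Q(x)|\leq|Q(x)|\sum_{j=1}^d\frac{(nT|z-x|)^j}{j!}.$$
For $|z-x|\leq r$ the sum is at most $e^{1/4}-1<\frac12$, which gives (1). For $z\in B_2$ it is at
most $e(4nT)^d$, which gives (2).
\end{proof}

The next Lemma is Demailly's approximation \cite{De}, with a weight at infinity which makes the
approximants polynomial.

\begin{lem}\label{ROOTS}
For each $\alpha\in[\frac1{2d},1]$ there is a real polynomial $K_\alpha$ on $\R^n$, of degree at
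most $10\alpha d$, which is positive on $Y$ and satisfies
$$|\log K_\alpha-2\alpha v|\leq C\log d\quad\text{on }Y .$$
\end{lem}

\begin{proof}
Consider the Hilbert space of entire functions $q$ on $\C^n$ with
$$\|q\|^2=\int_{\C^n}|q|^2|Q|^{-2\alpha}(1+|z|^2)^{-n-2}<\infty .$$
Since $|Q(z)|=O(|z|^d)$ at infinity, its elements are polynomials of degree less than
$\alpha d+2\leq5\alpha d$. Let $\{q_i\}$ be an orthonormal basis, and for $x\in\R^n$ put
$$K_\alpha(x)=\sum_i|q_i(x)|^2=\sup_{\|q\|\leq1}|q(x)|^2 .$$
Let $x\in Y$. The sub-mean value inequality on $\B(x,r)$ and Lemma \ref{GOOD}(1) give
$K_\alpha(x)\leq Cr^{-2n}|Q(x)|^{2\alpha}$.

For the lower bound, let $\chi$ be a cutoff supported in $\B(x,r)$, equal to $1$ on $\B(x,r/2)$,
with $0\leq\chi\leq1$ and $|\dbar\chi|\leq C/r$. We apply Theorem \ref{HORMANDER} of the Appendix
with the plurisubharmonic weight $\psi=2\alpha\log|Q|+2n\log|z-x|$. It gives a function $h$ with
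$\dbar h=\dbar\chi$ and
$$\int|h|^2|Q|^{-2\alpha}|z-x|^{-2n}(1+|z|^2)^{-2}\leq Cr^{-2}|Q(x)|^{-2\alpha}.$$
Near $x$ the function $h$ is holomorphic and $|z-x|^{-2n}$ is not integrable, so $h(x)=0$. Thus
$q=\chi-h$ is entire and $q(x)=1$. Since $|z-x|^{2n}\leq C(1+|z|^2)^n$, we have
$\|q\|^2\leq Cr^{-2}|Q(x)|^{-2\alpha}$. Hence $K_\alpha(x)\geq cr^2|Q(x)|^{2\alpha}$. Finally,
$\log(1/r)\leq C\log d$.
\end{proof}

\subsection{The estimate for polynomial maps}

Define $J_Q$ by \eqref{HJ}, with $Q$ in place of $F$.

\begin{lem}\label{POLY}
We have $\int_YJ_Q\,dx\leq Cd^3(\log d)^2$.
\end{lem}

\begin{proof}
We use the following form of B\'ezout's theorem. Let $Y'\subset B_2$ be measurable. For
$i=1,2,3$ let $R_i$ be a quotient of real polynomials of degree at most $d_i$, whose denominator
does not vanish on $Y'$. Let $\phi_i$ be either $R_i$ or, if $R_i>0$ on $Y'$, $\log R_i$. If
$\phi_i(Y')$ lies in an interval of length $\ell_i$, then
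\begin{equation}\label{BEZOUT}
\int_{Y'}|d\phi_1\wedge d\phi_2\wedge d\phi_3|\,dx\leq C\prod_{i=1}^3d_i\ell_i .
\end{equation}
Indeed, on each three-dimensional coordinate slice, the map $(\phi_1,\phi_2,\phi_3)$ takes any
given value at no more than $d_1d_2d_3$ points with non-zero Jacobian. So \eqref{BEZOUT} follows
from the area formula and Fubini's theorem.

Let $Y'$ be the part of $Y$ on which a given component $Q_s$ has the largest absolute value. On
$Y'$ put $w_i=Q_i/Q_s\in[-1,1]$. Since $v=\log|Q_s|+\frac12\log\sum_jw_j^2$, we have
$$\frac{dQ_i}{Q_s}=dw_i+w_i\,dv-w_i\,\frac{\sum_jw_j\,dw_j}{\sum_jw_j^2}.$$
The coefficients are bounded, because $w_s=1$. Therefore
$$J_Q\leq C\sum_{i,j,l}|dw_i\wedge dw_j\wedge dw_l|+C\sum_{i,j}|dv\wedge dw_i\wedge dw_j|
\quad\text{on }Y' .$$
By \eqref{BEZOUT}, the first sum has integral at most $Cd^3$.

For the second sum, choose $\kappa$ with $d\leq2^\kappa<2d$, and write $A_p=K_{2^{-p}}$ for
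$0\leq p\leq\kappa$. On an open set containing $Y$ we have the telescoping identity
\begin{equation}\label{TELESCOPE}
2v=\log\frac{|Q|^2}{A_0}+\sum_{p=0}^{\kappa-1}2^p\log\frac{A_p}{A_{p+1}^2}+2^\kappa\log A_\kappa .
\end{equation}
Each of the $\kappa+2$ logarithms on the right has oscillation at most $C\log d$ on $Y$. This
follows from Lemma \ref{ROOTS}, together with Lemma \ref{GOOD}(2) for the last one. Moreover, a
logarithm with coefficient $2^p$ is taken of a quotient of polynomials of degree at most
$10\cdot2^{-p}d$. By \eqref{BEZOUT}, each term of \eqref{TELESCOPE} contributes at most
$$C\,2^p\cdot(2^{-p}d\log d)\cdot d^2=Cd^3\log d$$
to $\int_{Y'}|dv\wedge dw_i\wedge dw_j|\,dx$. Since $\kappa+2\leq C\log d$, the Lemma follows.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{NONCONC}}

Let $Q$ be the Taylor polynomial of $F$ at $0$ of degree $d=\lceil C_1N\log N\rceil$. It is
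non-zero because $Q(0)=F(0)$. The homogeneous Taylor term of $F$ of degree $j$ is bounded by
$(|z|/20)^j$. Hence $|F-Q|\leq e^{-d}$ on $\B_3$, and $|DF-DQ|\leq Ce^{-d}$ on $B_2$. Let
$$X=(B_2\setminus Y)\cup\{x\in B_2:|F(x)|\leq e^{-d/3}\}.$$
If $C_1\geq1$ is large enough, then $|X|\leq CN^{-6}$ by Lemmas \ref{CARTAN} and \ref{GOOD}. By
Lemma \ref{ROUGH},
$$\int_XJ^{2/3}\,dx\leq CN^2 .$$

Corresponding $3\times3$ minors of $DF$ and $DQ$ differ by at most $Ce^{-d}$ on $B_2$. On
$B_2\setminus X$ we have $|Q|\leq2|F|$ and $|F|^{-3}\leq e^d$, so $J\leq8J_Q+C$ there. Lemma
\ref{POLY} gives
$$\int_{B_2\setminus X}J\,dx\leq Cd^3(\log d)^2\leq CN^3(\log N)^5 .$$
By H\"older's inequality, $\int_{D\setminus X}J^{2/3}\,dx\leq CN^2(\log N)^{10/3}|D|^{1/3}$.
Adding the two contributions proves the Proposition. \qed

\section{\label{COMPLETION} Extrema on planes: Proof of Proposition \ref{MAINPROP} and
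Theorem \ref{MAIN}}

Let $L=C_2N\log\log N$ and $D=\{x\in B_2:|F(x)|<e^{-L}\}$. By Lemma \ref{CARTAN}, we can choose
$C_2\geq1$ so that $|D|\leq C(\log N)^{-12}$. A point $x$ counted by $E(P)$ is a zero of $f_P$
with $\det H_V(x)>0$. Thus $E\leq E_1+E_2+E_3$, where the three terms count the points which
satisfy, respectively,
\begin{enumerate}
\item $x\notin D$ and $\det H_V(x)\geq1$;
\item $0<\det H_V(x)<1$;
\item $x\in D$.
\end{enumerate}

At a point of the first kind, $\det Df_P=|F|^2\det H_V\geq e^{-2L}$. If $P$ meets $B_2$, choose
orthonormal coordinates on $P$ centered at its point nearest to $0$. Then $f_P$ extends
holomorphically to the ball of radius $10$ in the complexified plane, with $|f_P|\leq1$. By Lemma
\ref{KEY} with $k=2$,
$$E_1(P)\leq CL\log\frac4{|f_P(x_0)|}\qquad\text{for every }x_0\in P\cap B_3 .$$
The disc $P\cap B_3$ has area at least $5\pi$, so averaging over $x_0$ gives
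$E_1(P)\leq CL\,N(P)$. By \eqref{NP},
$$\int E_1(P)\,dP\leq CNL .$$

For the other two terms we use the Kac--Rice formula, Lemma \ref{KACRICE} of the Appendix. It
gives $\int E_2(P)\,dP\leq C$ at once. Combined with Lemma \ref{THIRD} and Proposition
\ref{NONCONC}, it also gives
$$\int E_3(P)\,dP\leq C\int_D(1+J^{2/3})\,dx
\leq CN^2\left(1+(\log N)^4|D|^{1/3}\right)\leq CN^2 .$$
The sum of the three bounds is at most $CN^2\log\log N$. This proves Proposition \ref{MAINPROP}.
Together with Proposition \ref{INDEX} and \S\ref{REDUCTION}, it proves Theorem \ref{MAIN}. \qed

\section{Eigenfunctions: Proof of Theorem \ref{EIGEN}}

Constants in this section depend on $(M,g)$. The function $U(x,t)=e^{\lambda t}\phi(x)$ is
harmonic on $M\times\R$, and
$$\ccal(U)=\scal(\phi)\times\R .$$
Choose finitely many analytic coordinate charts on $M$, each defined on a ball of radius $3$,
such that the concentric balls $B'$ of radius $\frac12$ cover $M$. In each chart, $U$ solves an
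equation on $B_2\subset\R^{m+1}$ which satisfies \eqref{EQ} and \eqref{ANALYTIC} with $\Lambda$
independent of $\lambda$.

The doubling estimate of Donnelly--Fefferman \cite{DF} implies that
$\sup_{B'}|\phi|\geq e^{-C\lambda}\sup_M|\phi|$ for each of these fixed balls. Since
$$\osc_{B_2}U\leq2e^{2\lambda}\sup_M|\phi|,\qquad
\osc_{B_1}U\geq(e^{\lambda/2}-1)\sup_{B'}|\phi|,$$
the hypothesis \eqref{DOUBLING} holds with $N=C\lambda$. The set $\scal(\phi)$ is a countable union
of analytic submanifolds, and $B'\times(-\frac12,\frac12)\subset B_1$. Theorem \ref{MAIN}, with
$n=m+1$, therefore gives
$$\hcal^{m-2}(\scal(\phi)\cap B')\leq C\,\hcal^{m-1}(\ccal(U)\cap B_1)
\leq C\lambda^2\log\log\lambda .$$
Summing over the charts completes the proof. \qed

\section{Appendix}

We record the integral formula used in \S\ref{COMPLETION} and the existence theorem used in
Lemma \ref{ROOTS}.

\subsection{The Kac--Rice formula for random planes}

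The following is a special case of the classical Kac--Rice formula \cite{AW}. We include the
proof. Let $u$ be $N$-normalized, and put $\nu=F/|F|$ on $B_3\setminus\ccal$. Let $d_xV$ be the
invariant probability measure on the $2$-dimensional subspaces of $\nu(x)^\perp$. When $n=3$ it is
a point mass.

\begin{lem}\label{KACRICE}
There is a constant $c_n>0$ such that, for every Borel function $g(x,V)\geq0$,
$$\int\sum_{\substack{x\in P\cap B_3\setminus\ccal\\ f_P(x)=0}}g(x,V)\;dP
=c_n\int_{B_3\setminus\ccal}\int g(x,V)\,|\det H_V(x)|\;d_xV\,dx .$$
\end{lem}

\begin{proof}
Both sides are integrals of $g$ against positive measures. Neither measure charges
$\{\det H_V=0\}$; for the left side this is Lemma \ref{GENERIC}. We may therefore assume that $g$
is continuous, with compact support in the open set
$\{x\in B_3\setminus\ccal,\ \det H_V(x)\neq0\}$. We compute in two ways the limit, as
$\epsilon\to0$, of
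$$\frac1{\pi\epsilon^2}\iint g(x,V)\,|\det H_V(x)|\;
{\bf 1}_{\{|\Pi_V\nu(x)|<\epsilon\}}\;dx\,dV .$$

For fixed $x$, the set $\{V:|\Pi_V\nu(x)|<\epsilon\}$ is a tube around the submanifold
$\{V\perp\nu(x)\}$, which has codimension two. The tube is invariant under the rotations which fix
$\nu(x)$, and its measure is $(c_n+o(1))\pi\epsilon^2$. Integrating first in $V$, we obtain the
right side.

Next write $dx\,dV=dA\,dP$. The map $\Pi_V\nu:P\to V$ has differential $H_V+O(|\Pi_V\nu|)$,
uniformly near the support of $g$. For small $\epsilon$, the inverse function theorem shows that
the integrand on $P$ is supported in boundedly many neighborhoods of zeros of $f_P$. Each has
diameter $O(\epsilon)$ and is mapped diffeomorphically onto the disc of radius $\epsilon$. These
bounds are uniform in $P$. A change of variables and dominated convergence give the left side.
\end{proof}

\subsection{H\"ormander's theorem}

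\begin{theo}\label{HORMANDER} \cite[Theorem 4.4.2]{Ho2}
Let $\psi$ be plurisubharmonic on $\C^n$, and let $\eta$ be a $\dbar$-closed $(0,1)$-form with
$\int|\eta|^2e^{-\psi}<\infty$. Then there is a locally square integrable function $h$ with
$\dbar h=\eta$ and
$$\int_{\C^n}|h|^2e^{-\psi}(1+|z|^2)^{-2}\leq\int_{\C^n}|\eta|^2e^{-\psi}.$$
\end{theo}

\end{document}
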